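\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{result}[theorem]{Result}
\def\PG{\mathrm{PG}}
\def\F{\mathbb{F}_q}
\def\FF{\mathcal{F}}
\def\OO{\mathcal{O}}
\def\CC{\mathcal{C}}
\def\II{\mathcal{I}}
\title{The smallest non-linear blocking sets:\\ uniqueness of the projective triangle and a gap above it}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a minimal blocking set of $\PG(2,p)$, $p$ a large prime, with fewer than $(3/2+c)p$ points is a line or a projective triangle, where $c>0$ is an absolute constant. Thus the extremal set for Blokhuis' bound is unique, and it is followed by a gap of linear size. We deduce that a minimal $k$-blocking set of $\PG(n,p)$ with fewer than $(3/2+c)p^k$ points is a $k$-space or a cone over a projective triangle. In $\PG(2,q)$, $q=p^h$, with $p$ large and $h$ arbitrary, the projective triangle is the only minimal blocking set that is not small and has fewer than $3q/2+c\max(p,\sqrt q)$ points.
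\end{abstract}

\section{Introduction and preliminaries}

Let $q=p^h$ with $p$ prime, and let $1\le k<n$. A point set of $\PG(n,q)$ which meets every $(n-k)$-space is a \emph{$k$-blocking set}; in the plane we just say \emph{blocking set}. It is \emph{minimal} if none of its points can be omitted, and \emph{small} if it has fewer than $3(q^k+1)/2$ points. It is \emph{linear} if its points are those spanned by the non-zero vectors of an $\mathbb F_p$-subspace of $\F^{n+1}$. A line containing exactly $m$ points of the set is a \emph{tangent} if $m=1$, and a \emph{secant}, or \emph{$m$-secant}, if $m\ge2$.

The linearity conjecture \cite{Sz08} asserts that small minimal $k$-blocking sets are linear. For $q=p$ it follows from the work of Blokhuis \cite{Bl} and Heim \cite{He}. Lavrauw, Storme and Van de Voorde \cite{LSV} proved it for $q=p^3$, $p\ge7$, and a recent preprint of Sziklai \cite{Sz26} settles the planar case for all $p\ge5$. This theory rests on the fact that subspaces meet a small minimal blocking set in $1\pmod p$ points, if at all \cite{Szo,SW}. At size $3(q+1)/2$, $q$ odd, that fact fails, and so does linearity. The counterexample is the projective triangle (see Subsection \ref{triangle}). This raises the following problem.
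\begin{itemize}
\item[(P)] \emph{Is the projective triangle the only minimal blocking set of size $3(q+1)/2$, and how far away is the next one?}
\end{itemize}

Answers are known for blocking sets $B$ of \emph{R\'edei type}, that is, with a $(|B|-q)$-secant. For $q=p$, uniqueness is due to Lov\'asz and Schrijver \cite{LS}, and G\'acs \cite{Ga} showed that the next size is at least $5p/3-O(1)$. For $q=p^2$ see \cite{GLS}, and for general $q$ see \cite{Cs}. Without the R\'edei hypothesis, Blokhuis, Brouwer and Wilbrink \cite{BBW} determined the examples of size $3(p+1)/2$ for $p<41$. They are projective triangles, apart from one more example for each of $p=7$ and $p=13$.

We treat arbitrary blocking sets in every large characteristic.

\begin{theorem}\label{main}
There are absolute constants $c>0$ and $p_0$ with the following property. If $q=p^h$, $p>p_0$, $h\ge1$, and $B$ is a minimal blocking set of $\PG(2,q)$ with
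$$\tfrac32(q+1)\le|B|<\tfrac32q+c\max(p,\sqrt q),$$
then $B$ is a projective triangle.
\end{theorem}

Together with Result \ref{lin} below, this gives the following.

\begin{corollary}\label{cor}
For $p>p_0$, a minimal blocking set of $\PG(2,q)$ with fewer than $\frac32q+c\max(p,\sqrt q)$ points is linear or a projective triangle.
\end{corollary}

Over prime fields we obtain a classification in all dimensions.

\begin{theorem}\label{high}
There are absolute constants $c'>0$ and $p_1$ with the following property. For every prime $p>p_1$ and all $1\le k<n$, a minimal $k$-blocking set of $\PG(n,p)$ with fewer than $(\frac32+c')p^k$ points is a $k$-space, or a cone with a $(k-2)$-dimensional vertex over a projective triangle.
\end{theorem}

The gap in Theorem \ref{main} has the right order of magnitude for $q=p$ and for $q=p^2$. Indeed, there are minimal blocking sets of size $(5p+4)/3$ in $\PG(2,p)$ when $p\equiv1\pmod3$, and of size $(3p^2+p)/2+1$ in $\PG(2,p^2)$; see \cite{Ga,GLS}. Our proof uses compactness and gives no numerical values for the constants.

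The proof starts from Blokhuis' lacunary polynomial. We keep one more term of the R\'edei polynomial, and find that the centres of mass of the secants through a point lie on a curve of low degree (Lemma \ref{centres}). These curves satisfy many local relations, which force almost all of $B$ onto a curve of bounded degree (Theorem \ref{oncurve}). In Section \ref{proof} we show that this curve is a triangle.

Several tools are borrowed. The overall plan resembles that of Green and Tao \cite{GT} for ordinary lines in the real plane. Interpolation on a random sample comes from Guth and Katz \cite{GK}, and the use of polynomials in a point and a slope from Lewko \cite{Le}. The polynomial $\Delta$ in Lemma \ref{centres} is the classical inflection curve of a vector field, see \cite{Pe}.

\subsection{Known results}

\begin{result}\label{blok}\cite{Bl}
A blocking set of $\PG(2,p)$, $p$ an odd prime, which contains no line has at least $3(p+1)/2$ points.
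\end{result}

\begin{result}\label{tang}\cite{BB}
Every point of a minimal blocking set $B$ of $\PG(2,q)$ lies on at least $2q+1-|B|$ tangents.
\end{result}

The next result is needed only for Corollary \ref{cor}.

\begin{result}\label{lin}\cite{Sz26}
If $p\ge5$, every small minimal blocking set of $\PG(2,q)$ is linear.
\end{result}

We also use the uniform position lemma, in the following form.

\begin{result}\label{upl}\cite[Chapter III, \S1]{ACGH}
Let $K$ have characteristic $0$, let $\CC$ be a union of distinct absolutely irreducible plane curves over $K$, and let $u,v$ be indeterminates. Consider the points where the line $y=ux+v$ meets $\CC$. Any two of them on the same component are interchanged by an automorphism of $\overline{K(u,v)}$ over $K(u,v)$ which fixes all the others.
\end{result}

This is usually stated for one component, and the same proof applies to several. A general tangent of a component is transversal to $\CC$ at its other points, so it yields a transposition. The Galois group is $2$-transitive on the points of that component, so conjugation yields all the other transpositions.

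\subsection{The projective triangle}\label{triangle}

Let $q$ be odd and let $\chi$ be the quadratic character of $\F^*$. The points
\begin{equation}\label{param}
(0,1,-a_1),\qquad(-a_2,0,1),\qquad(1,-a_3,0)\qquad(a_i\in\F^*)
\end{equation}
are collinear exactly when $a_1a_2a_3=1$. Choose signs with $\varepsilon_1\varepsilon_2\varepsilon_3=1$. The three coordinate vertices, together with the points (\ref{param}) for which $\chi(a_i)=\varepsilon_i$, form a blocking set of size $3(q+1)/2$. Each of its points lies on $(q-1)/2$ tangents. Any projective image of this set is a \emph{projective triangle}. Monomial matrices permute the four choices of signs transitively, so there are exactly four projective triangles with three given sides.

\section{Some bounds and the reduction to a curve}

Suppose that Theorem \ref{main} is false. Then there is a sequence of sets, none of them a projective triangle, which satisfies the following assumption. It stays in force until the end of Section \ref{proof}.
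\begin{itemize}
\item[(B)] $B$ is a minimal blocking set of $\PG(2,q)$ of size $q+d+1$, where $p\to\infty$, $d\ge(q+1)/2$, and $t:=2d+1-q=o(\rho)$, with $\rho:=\max(p,\sqrt q)$.
\end{itemize}
Fix a non-principal ultrafilter on the indices of the sequence. All limits are taken along it, and all statements are meant for a set of indices belonging to it. The letter $\delta$ denotes a positive constant, independent of the index, which may change between arguments. A set of points is \emph{large} if it has at least $\delta q$ elements for some $\delta$. Otherwise it has $o(q)$ elements.

Let $s_b$ be the number of secants through $b\in B$. By Result \ref{tang}, $s_b\le d+1$. The set $B$ contains no line. Looking at the lines through a point outside $B$, we see that every line has at most $d+1$ points of $B$.

\subsection{The centres of the secants}

Let $\ell$ be an $m$-secant with $p\nmid m-1$, and let $b\in B\cap\ell$. The mean of the other $m-1$ points of $B$ in the affine line $\ell\setminus\{b\}$ is the \emph{centre} of $\ell$ with respect to $b$. It is a projectively invariant notion.

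Choose affine coordinates $(x,y)$ so that the line at infinity is a tangent, and so that its point of $B$ is the vertical direction. If $b=(x_b,y_b)$ and $\ell$ is the line $y=ux+v$, then the value of $1/(x-x_b)$ at the centre is
$$\eta(b,\ell)=\frac1{m-1}\sum_{b'\in B\cap\ell,\ b'\neq b}\frac1{x_{b'}-x_b}.$$
The degree of a rational function is the larger of the degrees of its numerator and denominator.

\begin{lemma}\label{centres}
All but at most $t$ affine points $b\in B$ have the following properties.
\begin{enumerate}
\item[(1)] $s_b\ge q-d$.
\item[(2)] There is $\eta_b\in\F(u)$ of degree at most $t+1$ such that $p\nmid m-1$ and $\eta(b,\ell)=\eta_b(u)$ for all but at most $t$ of the non-vertical secants $\ell$ through $b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Regard the points of $B$ as linear forms in a vector $w$ of three variables, and let $R$ be their product. Then $R$ vanishes on $\F^3$. The homogeneous ideal of the rational points of the plane is generated by the forms $w_i^qw_j-w_iw_j^q$. Hence
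$$R=\det(w,w^{(q)},f),$$
where $w^{(q)}=(w_1^q,w_2^q,w_3^q)$ and $f$ is a vector of forms of degree $d$. Put
$$\Delta=\det\Big(w,\ f,\ \sum_if_i\,\partial f/\partial w_i\Big).$$
This is a form of degree $3d$. Up to a scalar it is independent of the choice of coordinates over $\F$.

Fix $b\in B$. For the moment, use coordinates in which $b$ is the vertical direction and the line at infinity is a tangent at $b$. Let $(a_i,y_i)$ be the other $q+d$ points. With $w=(X,T,1)$, $A=f_1-Xf_3$ and $C=f_2-Tf_3$ we have, after scaling,
$$R=T\prod_i(X-a_i+y_iT)=(X^q-X)C-(T^q-T)A,\qquad\Delta=A\,\theta(C)-C\,\theta(A),$$
where $\theta=A\partial_X+C\partial_T$. In particular $T$ divides $C$. Write $R/T=F+F_1T+\cdots$. Then
$$F=\prod_i(X-a_i)=X^qQ+P,\qquad F_1=F\sum_i\frac{y_i}{X-a_i}=X^qQ_1+P_1,$$
where $Q=(C/T)(X,0)$, $P=A(X,0)-XQ$, and
$$\deg Q=d,\qquad\deg P\le d+1,\qquad\deg Q_1\le d-1,\qquad\deg P_1\le d.$$
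Also $A(X,0)\ne0$, since otherwise $X^q-X$ divides $F$ and $b$ has only one tangent.

Let $k_a$ be the multiplicity of a root $a$ of $F$, and let $M=\prod_a(X-a)^{k_a-1}$. This polynomial has degree $q+d-s_b$ and divides $F$, $F'$ and $F_1$. So there are polynomials $U,W$ with
$$MU=QF'-Q'F=QP'-Q'P,\qquad MW=QF_1-Q_1F=QP_1-Q_1P.$$
Their degrees are at most $2d-\deg M=d+s_b-q\le t$.

Suppose that $U\ne0$. Then (1) follows. Put $Z=F/M$. At a root $a$ of $F$,
$$U(a)=Q(a)Z'(a)k_a,\qquad W(a)=Q(a)Z'(a)\sum_{a_i=a}y_i.$$
Thus, unless $a$ is one of the at most $t$ roots of $U$, we have $p\nmid k_a$, and the centre of the corresponding secant is $(a,W(a)/U(a))$. To return to the fixed coordinates, let $u_0$ be the slope of a non-vertical tangent at $b$, and put $\zeta=y-y_b-u_0(x-x_b)$. We may take $((x-x_b)/\zeta,\,1/\zeta)$ as the temporary coordinates. Then (2) holds with
$$\eta_b(u)=(u-u_0)\,\frac WU\Big(\frac1{u-u_0}\Big).$$

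It remains to count the points with $U=0$. Expanding $\Delta$ gives
$$\Delta\equiv-T\,A(X,0)\,(QP'-Q'P)\pmod{T^2}.$$
So every point of $B$ divides $\Delta$, and those with $U=0$ divide it twice. If $\Delta\ne0$, there are at most $3d-|B|\le t$ of the latter.

Suppose that $\Delta=0$. The polynomials $A$ and $C$ are coprime. Indeed, a common irreducible factor would be a point $b'$ of $B$; then $R/b'$ would vanish on $\F^2$, leaving at most one tangent at $b'$. Let $\varphi$ be an irreducible factor of $C$ whose multiplicity is prime to $p$. From $A\theta(C)=C\theta(A)$ we get $\varphi\mid\theta(\varphi)$. Hence $\varphi\mid A\varphi_X$, and so $\varphi_X=0$. Therefore $C_X=0$ and $Q'=0$. As $U=0$, also $P'=0$, so $F'=0$ and $p$ divides every $k_a$. This holds for each $b$, so all secants have at least $p+1$ points. Summing over all lines, with $m=|B\cap\ell|$, we obtain
$$4q^2\ge|B|(|B|-1)=\sum m(m-1)\ge(p+1)\sum(m-1)=(p+1)(dq+q+d).$$
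This is false for large $p$.
\end{proof}

Call the points described in Lemma \ref{centres} \emph{ordinary}. They have $s_b=(\frac12+o(1))q$. Summing over the secants, $\sum m=\sum_bs_b=(\frac34+o(1))q^2$ and $\sum(m-1)=dq+q+d$. Hence
\begin{equation}\label{counts}
\sum1=(\tfrac14+o(1))q^2,\qquad\sum(m-2)=(\tfrac14+o(1))q^2,\qquad\sum(m-3)=o(q^2).
\end{equation}
Summing instead over the secants through an ordinary point $b$ gives
\begin{equation}\label{local}
\sum_{\ell\ni b}(m-4)=|B|-1-3s_b=o(q).
\end{equation}
A secant is \emph{regular} if it is not vertical, its points of $B$ are ordinary, and Lemma \ref{centres}(2) applies to it at each of them. Only $o(q^2)$ secants are not regular.

\subsection{Generic families of secants}

Let $\OO$ be the ring of sequences of polynomials in $\F[u,v]$ of degree $o(\rho)$, taken modulo the ultrafilter. It is a domain, and we write $\FF$ for its field of fractions. The constants form a field $K$ of characteristic $0$, and $K(u,v)\subseteq\FF$. A non-zero element of $\OO$ has $o(q^2)$ zeros in $\F^2$.

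A \emph{family} is a set $E$ of at least $\delta q^2$ regular $m$-secants, for some fixed $m$ and $\delta$, each with an ordering $b_1,\dots,b_m$ of its points of $B$. By (\ref{counts}), any set of $\delta q^2$ secants contains a family. For each $i$ and small enough $\delta$, the points occurring at least $\delta q$ times as $b_i$ form a large set, and they account for a subfamily. We say that these points occur \emph{often} as $b_i$.

A member $y=ux+v$ of $E$ gives values to $u$, to $v$, and to the first coordinates $x_1,\dots,x_m$ of its points. The elements of $\OO[X_1,\dots,X_m]$ which vanish on all but $o(q^2)$ members generate a proper ideal of $\FF[X_1,\dots,X_m]$. This ring is Noetherian. So every family has a subfamily whose ideal does not grow on passing to further subfamilies. We call such a family \emph{generic}.

The ideal of a generic family is prime, because if a product vanishes on a family then one factor vanishes on a subfamily. We therefore obtain a field $\FF(x_1,\dots,x_m)$. A polynomial relation over $\OO$ holds in this field if and only if it holds on a subfamily, and then it holds on all but $o(q^2)$ members. The elements $x_i$ are distinct, and we put
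$$\eta_i=\frac1{m-1}\sum_{j\ne i}\frac1{x_j-x_i}.$$

The following lemma says that the data attached to two points of a secant are independent over $\FF$.

\begin{lemma}\label{indep}
In a generic family, let $i\ne j$, and let $z$ be one of the tuples $(x_j)$ and $(x_j,\eta_j)$. If $z$ is algebraically dependent over $\FF(x_i,\eta_i)$, then it is algebraically dependent over $\FF$.
\end{lemma}
\begin{proof}
Let $Z$ be a tuple of $r\le2$ variables, of the same length as $z$. There is a polynomial $\Theta$ over $\OO$ such that, on all but $o(q^2)$ members, $\Theta(x_i,\eta_i;Z)$ is a non-zero polynomial in $Z$ vanishing at $z$. Discard the other members.

For a point $b$ occurring as $b_i$, substitute $v=y_b-ux_b$, $x_i=x_b$ and $\eta_i=\eta_b(u)$, and clear the denominator. This gives a non-zero $\Theta_b\in\F[u,Z]$, of degree at most $e_0$ in $Z$ and at most $D_0$ in $u$. Here $e_0\ge1$ is fixed and $t+1\le D_0=o(\rho)$.

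Pass to a subfamily in which every point occurring as $b_j$ does so at least $\delta q$ times. The members with a given $b_j$ have distinct slopes and distinct points $b_i$, which we call the partners of $b_j$. Put
$$a=\lceil400/\delta\rceil,\qquad e=ae_0,\qquad D=eD_0=o(\rho).$$
Select each point of $B$ independently with probability $8D/(\delta q)$. By Chebyshev's inequality, a given $b_j$ has more than $2D$ selected partners with probability at least $3/4$. By Markov's inequality, there is a selection of at most $64D/\delta$ points such that $b_j$ has more than $2D$ selected partners in at least half of the members.

Let $\nu=\binom{e+r}r$. The polynomials $G(u,v,Z)$ of degree at most $D$ in $(u,v)$ and at most $e$ in $Z$ form a space of dimension $\binom{D+2}2\nu$. For each selected $b$ occurring as $b_i$, we require that $\Theta_b$ divide $G(u,y_b-ux_b,Z)$. The latter polynomial lies in a space of dimension $(D+1)\nu$. In that space, the multiples of $\Theta_b$ form a subspace of dimension at least
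$$(D-D_0+1)\binom{e-e_0+r}r\ge\Big(1-\frac3a\Big)(D+1)\nu.$$
So we impose at most $(64D/\delta)(3/a)(D+1)\nu<\binom{D+2}2\nu$ linear conditions, and there is a solution $G\ne0$.

Let $b$ occur as $b_j$ with more than $2D$ selected partners. Let $z_b(u)$ be $(x_b)$ or $(x_b,\eta_b(u))$, according to the choice of $z$. The numerator of $G(u,y_b-ux_b,z_b(u))$ has degree at most $D+e(t+1)\le2D$. It vanishes at the slope of the line joining $b$ to each selected partner, so it is zero. Thus $G(u,v,z)=0$ on a subfamily, and $G$ is a non-zero element of $\OO[Z]$.
\end{proof}

\begin{lemma}\label{alg}
In a generic family, suppose that $m\le3$, or that $m=4$ and $x_1,\eta_1$ are algebraic over $\FF$. Then all $x_i$ are algebraic over $\FF$.
\end{lemma}
\begin{proof}
Let $c_i=x_i+1/\eta_i$, possibly $\infty$, be the coordinate of the centre with respect to $b_i$. The M\"obius map $\lambda(X)=1/(X-x_1)-\eta_1$ sends $x_1$ to $\infty$ and $c_1$ to $0$. The elements $w_j=\lambda(x_j)$, $j\ge2$, are distinct and have sum zero. Since centres are projectively invariant,
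\begin{equation}\label{c2}
\frac{m-1}{\lambda(c_2)-w_2}=\sum_{j\ge3}\frac1{w_j-w_2}.
\end{equation}

If $m=2$, then $x_2=c_1$ and $x_1=c_2$, and Lemma \ref{indep} applies.

Let $m=3$. Then $w_3=-w_2$, and (\ref{c2}) gives $\lambda(c_2)=-3w_2$. So $c_2=\mu(x_2)$, where $\mu$ is a M\"obius map over $\FF(x_1,\eta_1)$ whose fixed points are $x_1$ and $c_1$. Suppose that $x_2$ is transcendental over $\FF$. By Lemma \ref{indep}, it is transcendental over $\FF(x_1,\eta_1)$, and $G(x_2,c_2)=0$ for some non-zero polynomial $G$ over $\FF$. The graph of $\mu$ is then a component of the curve $G=0$. Hence $\mu$, its fixed points, and $\lambda$ are defined over $\overline\FF$. Now $w_2=-w_3$ shows that $x_2$ is algebraic over $\FF(x_3)$, contradicting Lemma \ref{indep}. So $x_2$ is algebraic, and by symmetry so are $x_1$ and $x_3$.

Let $m=4$. By hypothesis $\lambda$ is defined over $\overline\FF$. We may assume that $w_2\ne0$. By (\ref{c2}),
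$$w_3+w_4=-w_2,\qquad(w_3-w_2)(w_4-w_2)=w_2\,(w_2-\lambda(c_2)).$$
So $x_3$ and $x_4$ are algebraic over $\FF(x_2,\eta_2)$, hence over $\FF$ by Lemma \ref{indep}. The first equation shows that $x_2$ is algebraic too.
\end{proof}

\subsection{A curve through almost all points}

From now on a \emph{curve} is a sequence of absolutely irreducible plane curves over $\F$ of fixed degree. Equivalently, it is an absolutely irreducible plane curve over $K$. Put $\beta_\Gamma=\lim|B\cap\Gamma|/q$, and call $\Gamma$ \emph{heavy} if $\beta_\Gamma>0$. Distinct curves share $O(1)$ points. So $\sum\beta_\Gamma\le3/2$, and there are at most countably many heavy curves. Every line has $\beta_\Gamma\le1/2$.

\begin{lemma}\label{web}
If $x_1$ is algebraic over $\FF$ in a generic family, then some curve contains a large set of points occurring as $b_1$.
\end{lemma}
\begin{proof}
Let $G(u,v,x_1)=0$, where $G(u,v,Z)\ne0$ has degree $D=o(\rho)$ in $(u,v)$ and fixed degree $e$ in $Z$. For the large set of points $b$ occurring often as $b_1$, the polynomial $G(u,y_b-ux_b,x_b)$ has $\delta q$ roots, so it is zero. For each such $b$ the same holds for some irreducible factor $G_i$ of $G$ over $\overline{\F}$. We say that $b$ belongs to $G_i$.

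Let $G_i$ have degrees $D_i$ and $e_i$, and put $H(u,x,y)=G_i(u,y-ux,x)$. This polynomial is also irreducible. Suppose first that $H$ involves $u$.

If $\rho=\sqrt q$, consider the coefficients of $H$ as a polynomial in $u$. They have no common factor, and their degrees are at most $D_i+e_i$. So at most $(D_i+e_i)^2$ points belong to $G_i$. The sum of these bounds is $o(q)$.

If $\rho=p$, then $D_i<p$, so $H_u$ is non-zero and coprime to $H$. By Gauss' lemma, $G_i$ and $\partial_uG_i-Z\partial_vG_i$ are coprime in $\overline{\F}(u)[v,Z]$. Their bidegrees in $(v,Z)$ are at most $(D_i,e)$ and $(D_i,e+1)$. Each point belonging to $G_i$ gives a different common zero $(y_b-ux_b,x_b)$. By B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$, there are at most $D_i(2e+1)$ of them. Again the sum is $o(q)$.

If $H$ does not involve $u$, it is a polynomial in $(x,y)$ of degree $e_i\ge1$. There are at most $e$ such factors, so one of them vanishes on a large set of our points. It is defined over $\F$ up to a scalar, since otherwise it would share too many points with a conjugate.
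\end{proof}

\begin{theorem}\label{oncurve}
There are finitely many heavy curves, and their union contains all but $o(q)$ points of $B$.
\end{theorem}
\begin{proof}
We first show that $\sum\beta_\Gamma=3/2$. Suppose not. Enumerate the heavy curves and delete the first $j$ of them from $B$, letting $j$ tend to infinity slowly enough. This leaves a large set $B_0$ of ordinary points which meets every curve in $o(q)$ points.

By Lemmas \ref{alg} and \ref{web}, only $o(q^2)$ secants with $m\le3$ meet $B_0$. Sum (\ref{local}) over $b\in B_0$. The negative terms contribute $o(q^2)$, and so the positive terms do too. Since $m-1\le4(m-4)$ for $m\ge5$, all but $o(q^2)$ pairs in $B_0\times B$ span a $4$-secant.

By (\ref{counts}), at least $(\frac18-o(1))q^2$ secants have $m\le3$. Take a generic family of these. By Lemma \ref{alg}, it satisfies non-trivial relations $G_1(u,v,x_1)=0$ and $G_2(u,v,\eta_1)=0$ over $\OO$. For $b$ in the large set $B_1$ of points occurring often as $b_1$, it follows that
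$$G_1(u,y_b-ux_b,x_b)=0\quad\mbox{and}\quad G_2(u,y_b-ux_b,\eta_b(u))=0$$
identically in $u$. By the previous paragraph, there is a generic family of $4$-secants with $b_1\in B_1$ and $b_2\in B_0$. In this family $x_1$ and $\eta_1$ are algebraic over $\FF$. By Lemmas \ref{alg} and \ref{web}, some curve contains a large subset of $B_0$, a contradiction.

We can now choose a finite union $\CC_0$ of heavy curves which misses at most $q/100$ points of $B$. By (\ref{local}), an ordinary point $b$ lies on at least $(\frac16-o(1))q$ secants with $m\le4$. On at least $q/10$ of them, all points of $B$ other than $b$ lie on $\CC_0$. Call these secants \emph{short} for $b$.

Let $\Xi\subseteq\overline{K(u,v)}$ be the set of first coordinates of the points where $y=ux+v$ meets $\CC_0$. Let $\Lambda$ be the finite set of elements
$$\frac1{|I|}\sum_{\xi\in I}\frac1{\xi-\xi_0},\qquad\xi_0\in\Xi,\quad\emptyset\ne I\subseteq\Xi\setminus\{\xi_0\}.$$
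It is stable under conjugation, so it is the set of roots of some $\Phi\in K[u,v][Z]$. In a generic family with all its points on $\CC_0$ we have $\Phi(u,v,\eta_1)=0$. Hence $\Phi(u,v,\eta_b(u))=0$ for all but $o(q^2)$ pairs consisting of an ordinary point $b\in\CC_0$ and a secant which is short for $b$. For all but $o(q)$ points $b\in B\cap\CC_0$, therefore, $\Phi(u,y_b-ux_b,\eta_b(u))$ vanishes identically.

Let $\Gamma$ be a heavy curve not contained in $\CC_0$. The secants which are short for points of $\Gamma\setminus\CC_0$ contain a generic family with $b_m\in\Gamma$, $x_1,\dots,x_{m-1}\in\Xi$ and $\eta_1\in\Lambda$. By the definition of $\eta_1$, this confines $x_m$ to a finite subset of $\overline{K(u,v)}$ depending only on $\CC_0$. The point $(x_m,ux_m+v)$ is not algebraic over $K$, so it lies on only one curve over $K$. Thus there are finitely many possibilities for $\Gamma$.
\end{proof}

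\section{The proof of Theorem \ref{main}}\label{proof}

Let $\CC$ be the union of the heavy curves, which we now call \emph{components}. The argument splits according to the number of $2$-secants. We begin with some preparation.

In a generic family, each point $b_i=(x_i,ux_i+v)$ is one of the intersection points of $\CC$ with the line $y=ux+v$. It is a generic point of its component, and $u$ is transcendental over $K(b_i)$. We shall use two observations.
\begin{itemize}
\item[(a)] If $S,S'\subseteq B$ are large sets on distinct components, there is a generic family with $b_1\in S$ and $b_2\in S'$. Indeed, after removing the common points of the two components, each line accounts for $O(1)$ pairs in $S\times S'$.
\item[(b)] Let $\phi$ be a rational function over $K$. If $\eta_1=\phi(b_1,u)$ in a generic family, then $\eta_b(u)=\phi(b,u)$ identically for a large set $S$ of points $b$ occurring often as $b_1$. Consequently $\eta_1=\phi(b_1,u)$ in \emph{every} generic family with $b_1\in S$.
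\end{itemize}

For a component $\Gamma$ with equation $f=0$, let $\tau_\Gamma(b,u)$ be the sum of $1/(x-x_b)$ over the points other than $b$ in which $\Gamma$ meets the line of slope $u$ through $b$. Write $f(x_b+z,y_b+uz)=g_0+g_1z+g_2z^2+\cdots$. If $b\notin\Gamma$, then
\begin{equation}\label{trace}
\tau_\Gamma(b,u)=-\frac{g_1}{g_0}=-\frac{f_x(b)+uf_y(b)}{f(b)},
\end{equation}
which is a polynomial in $u$. If $b$ is a generic point of $\Gamma$ and $\deg\Gamma\ge2$, then $\tau_\Gamma=-g_2/g_1$. This has a pole at the slope of the tangent at $b$, since in characteristic $0$ a generic point is not a flex.

\begin{lemma}\label{full}
Suppose that $\eta_1\in K(x_1,u,v)$ in a generic family. Let $\II$ be the set of components containing one of $b_2,\dots,b_m$. Then $b_2,\dots,b_m$ are all the points, other than $b_1$, in which the secant meets the curves of $\II$. In particular,
$$(m-1)\eta_1=\sum_{\Gamma\in\II}\tau_\Gamma(b_1,u).$$
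\end{lemma}
\begin{proof}
Otherwise Result \ref{upl} gives an automorphism which fixes $u,v,x_1$, replaces some $x_j$ by a different element, and fixes the other $x_i$. It changes $\eta_1$, contrary to the hypothesis.
\end{proof}

\subsection{Case 1: there are at least $\delta q^2$ two-secants}

We show that this case does not occur.

\begin{lemma}\label{conc}
In Case 1, all components are lines through one point $O$. Moreover, there are distinct components $L_1,L_2$ and a large set $S_1\subseteq B\cap L_1$ such that, for $b\in S_1$, every regular secant through $b$ has its centre with respect to $b$ on $L_2$.
\end{lemma}
\begin{proof}
Take a generic family of $2$-secants, with $b_i$ on the component $\Gamma_i$. Let $b$ occur often as $b_1$. The point $b+(1,u)/\eta_b(u)$ lies on $\Gamma_2$ for $\delta q$ values of $u$, hence identically. So the projection of $\Gamma_2$ from $b$ is birational, and $b$ has multiplicity $\deg\Gamma_2-1$ on $\Gamma_2$. This holds for a large set of points $b$. Therefore $\Gamma_2$ is a line, or $\Gamma_2=\Gamma_1$ is a conic. The same is true with the indices exchanged.

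In either case $\eta_1=\tau_{\Gamma_2}(b_1,u)$. By (b), there is a large set $S_1\subseteq B\cap\Gamma_1$ with
\begin{equation}\label{special}
\eta_b(u)=\tau_{\Gamma_2}(b,u)\qquad(b\in S_1).
\end{equation}
Lemma \ref{full} therefore applies to every generic family with $b_1\in S_1$, and it gives
\begin{equation}\label{compare}
(m-1)\tau_{\Gamma_2}(b_1,u)=\sum_{\Gamma\in\II}\tau_\Gamma(b_1,u).
\end{equation}

\emph{Step 1: $\Gamma_1$ and $\Gamma_2$ are lines.} Suppose that they are the same conic. A conic has $q+1$ points, so there is another component. Join $S_1$ to it by (a). Comparing poles in (\ref{compare}) gives $\Gamma_1\in\II$ and $m=2$. But then $\II$ has at least two elements, so $m\ge3$, a contradiction.

So $\Gamma_1,\Gamma_2$ are distinct lines $L_1,L_2$, meeting in a point $O$. Now (\ref{special}) is the assertion about centres.

\emph{Step 2: every other component $\Gamma$ meets $L_1$ and $L_2$ only in $O$.} Join $S_1$ to $B\cap\Gamma$ by (a). Then $\Gamma\in\II$ and $L_1\notin\II$. Let $f$ be the product of the equations of the curves in $\II$, so that $\deg f=m-1$. Let $l$ be the equation of $L_2$. By (\ref{trace}) and (\ref{compare}), both partial derivatives of $f/l^{m-1}$ vanish along $L_1$. So this quotient is a non-zero constant on $L_1$. As $f$ and $l^{m-1}$ have equal degrees, the projective curve $f=0$ meets $L_1$ only in $O$. The same argument applies to $L_2$.

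In particular, all linear components pass through $O$. No component is a conic, since a conic cannot have two tangents at $O$.

\emph{Step 3: no component $\Gamma$ has degree $r\ge3$.} Suppose that one does, and put $A=B\cap\Gamma$. We claim that all but $o(q^2)$ of the secants meeting $A$ contain exactly $r$ points of $A$ and have $m\ge r+1$.

Otherwise there is a family $E$ of counterexamples with $b_1\in A$. Let $A'$ be the large set of points occurring often as $b_1$ in $E$, and join $S_1$ to $A'$ by (a). By Lemma \ref{full}, applied at the point of $S_1$, the points of $B$ on these joining secants are all their intersections with certain components. These components include $\Gamma$ and $L_1$. So the joining secants have $m_0\ge r+1$ points. Applying (b) at the point of $A'$, we find a large set $A''\subseteq A'$ on which
$$(m_0-1)\eta_b(u)=\tau_\Gamma(b,u)+\sum_{\Gamma'}\tau_{\Gamma'}(b,u),$$
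the sum being over a fixed set of components $\Gamma'\ne\Gamma$. Now take a generic subfamily of $E$ with $b_1\in A''$. Lemma \ref{full} applies to it, and comparing poles gives $\Gamma\in\II$ and $m=m_0$. So almost none of its members is a counterexample. This contradiction proves the claim.

Write $\beta=\beta_\Gamma$. Ordinary points lie on $(\frac12+o(1))q$ secants, so the number of secants with the property in the claim is $(\beta/2r+o(1))q^2$. Counting pairs of points of $A$ gives $\beta^2\ge r(r-1)\beta/2r$, so $\beta\ge1$. These secants therefore contribute at least
$$\Big(\frac{r-1}{2r}-o(1)\Big)q^2\ge\Big(\frac13-o(1)\Big)q^2$$
to $\sum(m-2)$. This contradicts (\ref{counts}).
\end{proof}

\begin{theorem}\label{case1}
The number of $2$-secants is $o(q^2)$.
\end{theorem}
\begin{proof}
Suppose not, and apply Lemma \ref{conc}. Choose new coordinates in which $L_1$ is at infinity, $O$ is the vertical direction, and $L_2$ is $x=0$. Since lines have $\beta\le1/2$, there is at least one more component. Let the remaining components be $x=\sigma_j$, $0\le j\le J$, and let $\{\sigma_j\}\times A_j$ be their affine points of $B$. Let $S\subseteq\F$ be the set of slopes corresponding to $S_1\setminus\{O\}$, so that $|S|\ge\delta q$.

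Centres with respect to points at infinity are centres of mass. Hence
\begin{equation}\label{sum}
\sum_{j=0}^J\sigma_j\,1_{A_j}(\sigma_ju+v)=0\quad\mbox{in }\F
\end{equation}
for all but $o(q^2)$ pairs $(u,v)\in S\times\F$.

We isolate the term $j=0$ by repeated differencing. Let $Y$ be the set of tuples $(u,h_1,\dots,h_J)$ such that $u+\sum\omega_jh_j\in S$ for all $\omega\in\{0,1\}^J$. Applying the Cauchy--Schwarz inequality $J$ times gives $|Y|\ge\delta^{2^J}q^{J+1}$. For all but a proportion $o(1)$ of the elements $(u,h,v)$ of $Y\times\F$, equation (\ref{sum}) holds at all the points
$$\Big(u+\sum_{j\geq1}\omega_jh_j,\ v-\sum_{j\geq1}\omega_j\sigma_jh_j\Big).$$
For $j\ge1$, the $j$th term of (\ref{sum}) at these points does not depend on $\omega_j$. Taking the alternating sum over $\omega$, and using $\sigma_0\ne0$, we get
$$\sum_\omega(-1)^{|\omega|}\,1_{A_0}\Big(\sigma_0u+v+\sum_{j\ge1}\omega_j(\sigma_0-\sigma_j)h_j\Big)=0.$$
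The left side is an integer of absolute value at most $2^J<p$, so it vanishes as an integer. Its mean square over $Y\times\F$ is therefore $o(1)$. By Parseval's identity,
$$\sum_\psi|\widehat{1_{A_0}}(\psi)|^2\cdot\frac1{|Y|}\sum_{(u,h)\in Y}\prod_{j=1}^J\big|\psi((\sigma_0-\sigma_j)h_j)-1\big|^2=o(1).$$
Here $\psi$ runs over the additive characters of $\F$, and Fourier coefficients are normalised as averages.

For $\psi\ne1$, the proportion of $h\in\F$ with $|\psi(h)-1|<\epsilon$ is $O(\epsilon+1/p)$. Since $Y$ has positive density, the inner average is bounded below by a positive constant independent of $\psi\ne1$. So $\sum_{\psi\ne1}|\widehat{1_{A_0}}(\psi)|^2=o(1)$. But this sum tends to $\beta(1-\beta)$, where $\beta=\lim|A_0|/q\in(0,\frac12]$, a contradiction.
\end{proof}

\subsection{Case 2: there are $o(q^2)$ two-secants}

\begin{theorem}\label{case2}
The set $B$ is a projective triangle.
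\end{theorem}
\begin{proof}
By (\ref{counts}) and Theorem \ref{case1}, all but $o(q^2)$ of the $(\frac14+o(1))q^2$ secants are $3$-secants with their three points on $\CC$. A line which is not a component has $O(1)$ points on $\CC$. Counting ordered pairs of points of $B\cap\CC$, we find
$$\frac94=6\cdot\frac14+\sum_L\beta_L^2,$$
where $L$ runs over the linear components. So $\sum\beta_L^2=3/4$, whereas $\beta_L\le1/2$ and $\sum\beta_\Gamma=3/2$. It follows that $\CC$ consists of three lines, each with $\beta_L=1/2$.

Remove the intersection points of these lines. What remains of each line can be identified with a group $G$, in such a way that three points, one from each line, are collinear exactly when their product is $1$. Here $G$ is the additive group of $\F$ if the lines are concurrent, and $G=\F^*$, as in (\ref{param}), otherwise.

Let $\phi_i:G\to\{\pm1\}$ take the value $1$ exactly on the points of $B$ on the $i$th line. Each $\phi_i$ has mean $o(1)$. All three functions equal $1$ on a proportion $\frac14+o(1)$ of the triples with $a_1a_2a_3=1$, and any two entries of such a triple are independent. So the mean of $\phi_1(a_1)\phi_2(a_2)\phi_3(a_3)$ over these triples is $1-o(1)$. That is,
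$$\sum_\psi\widehat\phi_1(\psi)\widehat\phi_2(\psi)\widehat\phi_3(\psi)=1-o(1),$$
where $\psi$ runs over the characters of $G$.

By the Cauchy--Schwarz inequality and Parseval's identity, some $\psi$ has $|\widehat\phi_1(\psi)|=1-o(1)$. This character is non-trivial. It is unique, and hence equal to its conjugate. As $p$ is odd, $G=\F^*$ and $\psi=\chi$. The other characters contribute $o(1)$ to the sum. So there are signs with $\varepsilon_1\varepsilon_2\varepsilon_3=1$ such that $\phi_i=\varepsilon_i\chi$ outside a set of size $o(q)$.

Thus $B$ differs from a projective triangle $T$ in $o(q)$ points. If a point of $T$ were missing from $B$, its $(q-1)/2$ tangents to $T$ would contain distinct points of $B\setminus T$, which is impossible. Hence $T\subseteq B$, and $B=T$ by minimality.
\end{proof}

This contradicts the choice of the sequence in (B), and proves Theorem \ref{main}.

\section{The proof of Theorem \ref{high}}

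In this section $q=p$ is larger than a suitable absolute constant. All implied constants are absolute; in particular they do not depend on $n$ or $k$. We may assume that $c\le1/100$ in Theorem \ref{main}.

Call the two kinds of set in Theorem \ref{high} \emph{standard}. The \emph{sides} of a cone are the three $k$-spaces joining its vertex to the sides of its base. A $k$-space is its own only side. Each side contains at least $p^k/2$ points of the standard set.

\begin{lemma}\label{complete}
Let $B$ be a $k$-blocking set with $|B|\le1.51p^k$, and let $T$ be a standard $k$-blocking set with $|T\setminus B|\le p^k/100$. Then $T\subseteq B$.
\end{lemma}
\begin{proof}
Suppose that $z\in T\setminus B$, and let $\pi$ be a random $(n-k)$-space through $z$. It contains a given line through $z$ with probability less than $p^{-k}$, and a given plane through $z$ with probability less than $p^{-2k}$. In particular, it meets $B\setminus T$ with probability at most $|B\setminus T|p^{-k}$.

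If $T$ is a $k$-space, then $|B\setminus T|\le0.52p^k$, while $\pi\cap T=\{z\}$ with probability $1-O(1/p)$.

If $T$ is a cone, then $|B\setminus T|\le0.02p^k$. With probability $1-O(p^{-2})$, $\pi$ meets the $(k+1)$-space $\langle T\rangle$ in a line, and this line is uniformly distributed among the lines of $\langle T\rangle$ through $z$. Project from the vertex. If $z$ is outside the vertex, the image of the line is a tangent to the base with probability $\frac12-O(1/p)$. If $z$ is in the vertex, the image is a point outside the base with probability $1-O(1/p)$. In both events $\pi\cap T=\{z\}$.

So in every case some $\pi$ misses $B$, a contradiction.
\end{proof}

\begin{lemma}\label{k1}
A $1$-blocking set $B$ of $\PG(n,p)$ with $|B|<(\frac32+c)p$ contains a standard set.
\end{lemma}
\begin{proof}
For $n=2$ this follows from Theorem \ref{main} and Result \ref{blok}. Let $n\ge3$, and take a random linear map $\varphi:\mathbb F_p^{n+1}\to\mathbb F_p^3$. It kills a given point with probability $p^{-3}$, and it makes three given independent vectors dependent with probability at most $2/p$. So we can choose $\varphi$ to kill no point of $B$, and to make only $O(p^2)$ non-collinear triples of $B$ dependent.

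The image $\varphi(B)$ is a planar blocking set, so it contains a standard set. For each side, choose one preimage in $B$ of every point of the standard set on that side. These preimages form a set of at least $p/2$ points with $O(p^2)$ non-collinear triples. By averaging over pairs, all but $O(1)$ of them lie on a line, which $\varphi$ maps onto the side. If we obtain one line, or three coplanar lines, then $B$ contains all but $O(1)$ points of a standard set, and Lemma \ref{complete} applies.

Suppose that we obtain three non-coplanar lines $L_1,L_2,L_3$. Then $|L_i\setminus B|\ge0.48p$, and at most $p/100+O(1)$ points of $B$ lie on none of the lines. All but $O(p^2)$ triples in $L_1\times L_2\times L_3$ span a plane containing no $L_i$. For such a triple, a random hyperplane meets the three lines in exactly these points with probability $(1-O(1/p))p^{-3}$. So a random hyperplane misses $B$ with probability at least $0.48^3-0.01-O(1/p)>0$, a contradiction.
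\end{proof}

Put $\gamma_1=\frac32+c$ and $\gamma_k=\gamma_{k-1}-p^{-(k-1)/3}$ for $k\ge2$. For large $p$ we have $\gamma_k\ge\frac32+\frac c2$ for all $k$. So the next statement implies Theorem \ref{high}, with $c'=c/2$.

\begin{theorem}
A $k$-blocking set $B$ of $\PG(n,p)$ with $|B|<\gamma_kp^k$ contains a standard set.
\end{theorem}
\begin{proof}
We use induction on $k$, starting from Lemma \ref{k1}. Let $k\ge2$.

For a point set $Y$ and a random hyperplane $H$, the mean of $|Y\cap H|$ lies between $|Y|/2p$ and $|Y|/p$. Its variance is at most $|Y|/p$, because the events $z\in H$ are pairwise negatively correlated. Now $B\cap H$ is a $(k-1)$-blocking set of $H$. By Chebyshev's inequality and the induction hypothesis, it contains a standard set $T_H$ with probability at least $1-2p^{-1/3}$.

Call a $(k-1)$-space \emph{rich} if it has at least $p^{k-1}/2$ points of $B$, and call a $k$-space \emph{dense} if it has at least $p^k/12$ points of $B$. The sides of $T_H$ are rich. Two $k$-spaces share fewer than $2p^{k-1}$ points, so there are $O(1)$ dense $k$-spaces.

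We claim that the number $M$ of rich spaces lying in no dense $k$-space is less than $p^k/4$. Suppose not. By the Cauchy--Schwarz inequality, summing over ordered pairs of these spaces,
$$\sum|\Sigma\cap\Sigma'\cap B|\ge\frac{(Mp^{k-1}/2)^2}{2p^k}=\frac{M^2p^{k-2}}8.$$
Equal pairs, and pairs meeting in dimension at most $k-3$, contribute $O(M^2p^{k-3})$. Every other pair contributes at most $2p^{k-2}$. So some $\Sigma$ meets at least $M/20\ge p^k/80$ of the others in a $(k-2)$-space.

Let $\Pi$ be a $k$-space through $\Sigma$, and put $Y=B\cap\Pi\setminus\Sigma$. Then $|Y|<p^k/12$, while a rich space $\Sigma'\ne\Sigma$ in $\Pi$ contains at least $p^{k-1}/3$ points of $Y$. By Chebyshev's inequality in $\Pi$, the number of such $\Sigma'$ is at most
$$2p^k\cdot\frac{|Y|/p}{(p^{k-1}/4)^2}=32|Y|p^{1-k}.$$
Summing over $\Pi$ gives $p^k/80\le64p$, which is false for large $p$. This proves the claim.

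A given $(k-1)$-space lies in a proportion less than $p^{-k}$ of the hyperplanes. So for at least half of the hyperplanes $H$, the set $T_H$ exists, each of its sides lies in a dense $k$-space, and $H$ contains no non-empty intersection of dense $k$-spaces. For such an $H$, the sides of $T_H$ have the form $H\cap\Pi_i$ with $\Pi_i$ dense.

If there is one side, then $T_H=H\cap\Pi_1$. If there are three, then the $\Pi_i$ meet pairwise in three distinct $(k-1)$-spaces. So they are hyperplanes of a common $(k+1)$-space, defined there by independent linear forms. By Subsection \ref{triangle}, $T_H$ is the section by $H$ of one of the four standard cones with sides $\Pi_1,\Pi_2,\Pi_3$.

There are only $O(1)$ possibilities altogether. Hence some standard $k$-blocking set $T$ satisfies $T\cap H\subseteq B$ for a proportion at least $\delta$ of the hyperplanes, with $\delta>0$ absolute. These hyperplanes miss $T\setminus B$, so Chebyshev's inequality gives $|T\setminus B|\le4p/\delta\le p^k/100$. By Lemma \ref{complete}, $T\subseteq B$.
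\end{proof}

\end{document}
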